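\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{conj}{Conjecture}[section]
\newtheorem{defi}[conj]{Definition}
\newtheorem{thmI}[conj]{Theorem I}
\newtheorem{thmII}[conj]{Theorem II}
\newtheorem{thm}[conj]{Theorem}
\newtheorem{cor}[conj]{Corollary}
\newtheorem{prop}[conj]{Proposition}
\newtheorem{lem}[conj]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\gen}{\operatorname{gen}}

\title{A short proof of transcendence degree estimates for exponentials of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two tuples $\theta\in\R^m$ and $\kappa\in\R^n$, each with $\Q$-linearly independent entries, let $T$ be the transcendence degree of the numbers $\exp(\theta_i\kappa_j)$. Massold gave a lower bound for $T$ of order $\sqrt{\min(m,n)}$, and derived $T\geq\frac{mn}{m+n}-1$ from the conjecture on intersections with tori. We obtain both results by a shorter argument, which improves the first to $T\geq[(\min(m,n)+1)/3]$ for $m,n\geq3$. The proof of this bound uses Philippon's criterion and Ax's theorem, and no result on unlikely intersections.
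\end{abstract}

\tableofcontents

\section{Introduction}

For a subvariety $X\subset\Gm^N$ and an integer $g$, let $X(g)$ be the set of points of $X$ that lie in an algebraic subgroup of dimension at most $g$. These are the points whose coordinates generate a multiplicative group of rank at most $g$. The following is the part of \cite[Conjecture 1.1]{Ma} that concerns points.

\begin{conj}\label{cit}
If $X\subset\Gm^N$ is irreducible, defined over $\Qb$, and contained in no proper algebraic subgroup, then $X(N-\dim X-1)$ is not Zariski dense in $X$.
\end{conj}

We write $T(\Theta)$ for the transcendence degree over $\Q$ of the coordinates of $\Theta$, and $|\cdot|$ for the maximum norm. Exponentials of vectors and matrices are taken entrywise. A tuple $\theta\in\C^m$ is \emph{regular} if $\theta_1,\dots,\theta_m,\pi i$ are linearly independent over $\Q$. For real tuples this just means that the entries are linearly independent. We abbreviate $T((\exp(\theta_i\kappa_j))_{i,j})$ to $T(\theta,\kappa)$.

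The next notion, from \cite{Ma}, occurs in some of the statements. It plays no part in our estimates for $T(\theta,\kappa)$ in terms of $m$ and $n$.

\begin{defi}
A regular $\theta\in\C^m$ is $(\mu,t)$-generic if there are $A\in GL_m(\Q)$ and $c>0$ with the following property. For each large $D$, some $\mu$-element set $I\subset\{1,\dots,m\}$ satisfies
\[ |\exp(l\cdot A\theta)-1|\geq\exp(-cD^t) \]
for all nonzero $l\in\Z^m$ with support in $I$ and $|l|\leq D$. The largest such $\mu$ is denoted by $\gen(\theta,t)$; it is $0$ if there is none.
\end{defi}

Throughout, $t$ is a positive integer.

\begin{thmI}
Assume Conjecture \ref{cit}.
\begin{enumerate}
\item If $\theta\in\C^m$ is regular and $\gen(\theta,t)\leq m-t$, then $T(\exp\theta)\geq t$.
\item Let $\theta\in\R^m$ and $\kappa\in\R^n$ be regular. If $\gen(\theta,t)<m$ and $n\geq t$, or if $\gen(\kappa,t)<n$ and $m\geq t$, then $T(\theta,\kappa)\geq t$.
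\item All regular $\theta\in\R^m$ and $\kappa\in\R^n$ satisfy $T(\theta,\kappa)\geq\frac{mn}{m+n}-1$.
\end{enumerate}
\end{thmI}

\begin{thmII}
The following hold unconditionally.
\begin{enumerate}
\item If $\theta\in\C^m$ is regular and $\gen(\theta,t)\leq\frac{m-t}{\max(t-1,1)}$, then $T(\exp\theta)\geq t$.
\item If $\theta\in\R^m$ and $\kappa\in\R^n$ are regular, $1\leq\mu\leq m$ and $1\leq\nu\leq n$, then
\[ T(\theta,\kappa)\geq\min\left\{\frac{\mu\nu}{\mu+\nu}-1,\ n-\mu+2,\ m-\nu+2\right\}. \]
\end{enumerate}
\end{thmII}

\begin{cor}\label{cor}
Let $\theta\in\R^m$ and $\kappa\in\R^n$ be regular.
\begin{enumerate}
\item If $m,n\geq3$, then $T(\theta,\kappa)\geq\left[\frac{\min(m,n)+1}{3}\right]$.
\item If there are positive integers $\mu\leq\frac{m-t}{\max(t-1,1)}$ and $\nu\leq\frac{n-t}{\max(t-1,1)}$ with $\frac{\mu\nu}{\mu+\nu}>t$, then $T(\theta,\kappa)\geq t$.
\end{enumerate}
\end{cor}

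\begin{proof}
1. Let $t$ be the stated bound. Then $\min(m,n)\geq\max(3t-1,2t+1)$. Theorem II.2 with $\mu=\nu=2t+1$ gives $T(\theta,\kappa)\geq t-\frac12$, and $T(\theta,\kappa)$ is an integer.

2. We have $\mu,\nu\geq t+1$. Hence $m,n\geq t+(t+1)\max(t-1,1)\geq\max(3,3t-1)$, and part 1 applies.
\end{proof}

Theorems I and II of \cite{Ma} consist of Theorem I, Theorem II.1 and Corollary \ref{cor}.2 above. Theorem I.2 is worded there for complex tuples but proved for real ones, and its conclusion fails in the complex case.\footnote{Uncountably many $\xi\in\R$ have $\operatorname{dist}(q\xi,\Z)<e^{-q^2}$ for infinitely many integers $q$. For all but countably many of them, $\theta=2\pi i\xi\,(1,\log3/\log2)$ and $\kappa=(\log2/(2\pi i\xi))$ are regular. Then $\gen(\theta,1)<2$, while the two exponentials are $2$ and $3$.}

Under hypotheses that bound integer linear forms in $\theta$ and $\kappa$ from below, the estimate of Theorem I.3 is due to Philippon \cite{Ph} and was sharpened by Diaz \cite{Di}; see \cite[ch.~14]{LN}. Without them, even $T(\theta,\kappa)\to\infty$ is listed as open in \cite[\S2.3]{BHKS}. The idea of removing these hypotheses by studying multiplicative relations on the Zariski closure of the point $(\exp(\theta_i\kappa_j))$ is Massold's. His unconditional bound rests on Maurin's theorem \cite{Mau} and on an unpublished extension of a theorem of Habegger \cite{Ha}. Very recently OpenAI has announced proofs of Schanuel's conjecture and of the Zilber--Pink conjecture, as reported in \cite{La} and \cite{DO}. The second would make Theorem I unconditional. We use neither.

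Our proof of Theorem II.2 has two steps. If $T(\theta,\kappa)$ is small, the matrix $(\theta_i\kappa_j)$ is a limit of matrices that have $\Q$-linearly dependent rows or columns and whose exponentials lie on that Zariski closure (Proposition \ref{dep}). A dimension count with Ax's theorem shows that this forces $T(\theta,\kappa)$ to be large (Proposition \ref{count}). No height bound, induction on $t$, or division into generic and special tuples is needed. The first step also gives Theorem I.3. The use of Ax's theorem on analytic families has precedents in \cite{KZ} and \cite{BKW}.

Theorem II.1 is not needed for these estimates, and we treat it separately. Its proof uses the published theorems of Maurin and Habegger, and replaces the unpublished extension by a short argument.

We use Philippon's criterion in contrapositive form. The \emph{size} of a Laurent polynomial $\sum a_lx^l$ over $\Z$ is the maximum of the numbers $\sum_i|l_i|$ and $\log|a_l|$ over its nonzero terms.

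\begin{prop}\label{crit}
Let $\Theta\in\Gm^N(\C)$ and $d=T(\Theta)$. There is a constant $C$ such that for every large integer $D$ there are a number $S_D\in[D,CD^{d+1}]$ and a point $z_D\in\Gm^N(\C)$ with $|z_D-\Theta|\leq e^{-3S_D}$ and the following property:
\begin{equation}\label{van}
f(z_D)=0\quad\text{for all $f\in\Z[x^{\pm1}]$ of size $\leq D$ with $|f(\Theta)|\leq e^{-S_D}$.}
\end{equation}
\end{prop}

\begin{proof}
We apply the criterion in Jabbouri's form for a finite range of parameters (\cite{Ja}; see also \cite[ch.~8]{LN}). For a point $\omega$ of transcendence degree $d$ and for large $C$ and $D$, it says that the following is impossible: for each $S\in[D,CD^{d+1}]$ there is a family of integer polynomials of degree and logarithmic height at most $D$, of modulus at most $e^{-S}$ at $\omega$, and without a common zero within distance $e^{-3S}$ of $\omega$.

Take $\omega=(\Theta,\Theta^{-1})$, with coordinates $(x,x')$. For some $S$, the family of all such small polynomials has a common zero in that ball. The family includes the $x_ix_i'-1$, so this zero has the form $(z_D,z_D^{-1})$.
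\end{proof}

Theorems I.3 and II.2 need Proposition \ref{crit} only for infinitely many $D$. That case is the original criterion \cite[Th\'eor\`eme 2.11]{Ph}, with $S_D=CD^{d+1}$.

\section{Generic points}

Given $\Theta\in\Gm^N(\C)$, let $X$ be its Zariski closure over $\Qb$, so that $d=\dim X=T(\Theta)$. Fix $C$, $S_D$ and $z_D$ as in Proposition \ref{crit}.

\begin{lem}\label{dense}
\begin{enumerate}
\item We have $z_D\in X$ for all large $D$. If $z_D\in X(g)$ for infinitely many $D$, then $X(g)$ is Zariski dense in $X$.
\item Let $\Theta=\exp\theta$ with $\theta\in\C^m$ regular. If $\gen(\theta,t)\leq g<m$ and $d<t$, then $X(g)$ is Zariski dense in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Apply (\ref{van}) to generators of the ideal of $\Theta$ over $\Q$. For large $D$, this puts $z_D$ on a Galois conjugate of $X$. Since $z_D\to\Theta$ and $X$ is the only conjugate through $\Theta$, we get $z_D\in X$. The Zariski closure of $X(g)$ is defined over $\Qb$. If it contains infinitely many terms $z_D$, then it contains $\Theta$ and so equals $X$.

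2. The tuple $\theta$ is not $(g+1,t)$-generic. So for infinitely many $D$, every set of $g+1$ indices supports a nonzero $l\in\Z^m$ with $|l|\leq D$ and
\[ |\Theta^l-1|<\exp(-C(mD)^t)\leq\exp(-S_{mD}). \]
By (\ref{van}), $z_{mD}^{\,l}=1$. Thus any $g+1$ coordinates of $z_{mD}$ are multiplicatively dependent, and part 1 applies.
\end{proof}

Now let $\theta\in\R^m$ and $\kappa\in\R^n$ be regular, and put
\[ Z_0=(\theta_i\kappa_j)_{i\leq m,\,j\leq n},\qquad \Theta=\exp Z_0\in\Gm^{mn}(\C). \]
We call this the \emph{product case}. For large $D$ we can write $z_D=\exp Z_D$ with $|Z_D-Z_0|=O(e^{-3S_D})$. For $l\in\Z^m$ and $r\in\Z^n$ put $x^{l\otimes r}=\prod_{i,j}x_{ij}^{l_ir_j}$, so that
\[ \Theta^{l\otimes r}=\exp((l\cdot\theta)(r\cdot\kappa)),\qquad z_D^{\,l\otimes r}=\exp(l^{\top}Z_D\,r). \]
The standard basis of $\Z^n$ is $e_1,\dots,e_n$. Vectors with $\mu\leq m$ or $\nu\leq n$ entries are padded with zeros when necessary.

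\begin{prop}\label{dep}
In the product case, let $1\leq\mu\leq m$ and $1\leq\nu\leq n$ satisfy $d+1<\frac{\mu\nu}{\mu+\nu}$. Then for every large $D$, the first $\mu$ rows or the first $\nu$ columns of $Z_D$ are linearly dependent over $\Q$.
\end{prop}

The appendix contains a complete proof, which needs only (\ref{van}), the box principle and B\'ezout's inequality.

\section{Special points}

\begin{thm}[{Ax \cite[Theorem 3]{Ax}}]\label{ax}
Let $f_1,\dots,f_s$, with $s\geq1$, be holomorphic functions on a connected complex manifold, no nontrivial $\Q$-linear combination of which is constant. Then $\C(f_1,\dots,f_s,e^{f_1},\dots,e^{f_s})$ has transcendence degree at least $s+1$ over $\C$.
\end{thm}

\begin{prop}\label{count}
In the product case, suppose that $Z_0$ is the limit of a sequence of matrices $Z$ with $\exp Z\in X$ whose first $\mu$ rows are linearly dependent over $\Q$. Then $d\geq n-\mu+2$.
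\end{prop}

\begin{proof}
For each term $Z$ choose $\lambda\in\Q^\mu$ with $\lambda^\top Z=0$, scaled so that a coordinate of largest modulus equals $1$. After passing to a subsequence, this is always the same coordinate, and the $\lambda$ converge to some $\lambda_0$. Let $H\subset\C^\mu$ be the affine hyperplane on which that coordinate is $1$. All our pairs $(Z,\lambda)$ lie in the closed analytic set
\[ \{(Z,\lambda)\in\C^{m\times n}\times H:\ \exp Z\in X,\ \lambda^\top Z=0\}. \]
Its irreducible components form a locally finite family \cite[ch.~9]{GR}. So one component $W$ contains infinitely many terms of the sequence, and hence also their limit $(Z_0,\lambda_0)$. Fix one of these terms and call it $(Z_*,\lambda_*)$.

Let $E\subset\C^{m\times n}$ be the smallest linear subspace defined over $\Q$ such that $W\subset(Z_0+E)\times H$, and let $s=\dim E$. The linear map
\[ E\to\C^n,\qquad M\mapsto\lambda_*^\top M \]
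is defined over $\Q$. It sends $Z_0-Z_*$ to $(\lambda_*\cdot\theta)\kappa$, which lies in no rational hyperplane because $\theta$ and $\kappa$ are regular. The map is therefore surjective. In particular $s\geq1$.

By this surjectivity, the algebraic set
\[ Y=\{(Z,\lambda)\in(Z_0+E)\times H:\ \lambda^\top Z=0\} \]
is smooth of dimension $s+\mu-1-n$ at $(Z_*,\lambda_*)$. The Zariski closure of $W$ is irreducible, lies in $Y$, and passes through this point. Hence the entries of $Z$, as functions on $W$, have transcendence degree at most $s+\mu-1-n$ over $\C$. Their exponentials have transcendence degree at most $d$, since $\exp Z\in X$.

Choose $s$ entries that form a coordinate system on $E$. By the minimality of $E$, no nontrivial $\Q$-linear combination of them is constant on $W$. The smooth locus of $W$ is connected and dense, so Theorem \ref{ax} gives
\[ s+1\leq(s+\mu-1-n)+d. \qedhere \]
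\end{proof}

The rest of this section serves only Theorem II.1. We quote three results on an irreducible variety $Y\subset\Gm^s$ of dimension $r$, defined over $\Qb$ and contained in no proper algebraic subgroup.
\begin{enumerate}
\item[(a)] If $r\leq1$, then $Y(s-2)$ is not Zariski dense in $Y$. This is \cite[Th\'eor\`eme 1.2]{Mau} for $r=1$, and trivial for $r=0$.
\item[(b)] If the image of $Y$ under every surjective homomorphism $\Gm^s\to\Gm^r$ has dimension $r$, then $Y(s-r-1)$ is not Zariski dense in $Y$ \cite[Corollary 3]{Ha}.
\item[(c)] There is a finite set $\Phi$ of nontrivial characters with the following property. If an irreducible complex subvariety of $Y$ has positive dimension and lies in a coset of codimension at least $r$, then some member of $\Phi$ is constant on it (\cite[Theorem 1.4]{BMZ}; see also \cite{Zi}).
\end{enumerate}

\begin{prop}\label{rank}
Let $\Theta\in\Gm^m(\C)$ have multiplicatively independent coordinates. If $t\geq2$, $g\geq0$, $d<t$ and $m>(t-1)(g+1)$, then $X(g)$ is not Zariski dense in $X$.
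\end{prop}

\begin{proof}
Suppose that it is dense. For a subspace $V\subset\Q^m$, project $\Theta$ to the quotient torus with character group $V\cap\Z^m$. Let $\Theta_V$ be the image, $X_V$ its Zariski closure over $\Qb$, and $d_V=\dim X_V$. Then $X_V$ lies in no proper algebraic subgroup, and $X_V(g)$ is dense in $X_V$.

Call $V$ \emph{stable} if $d_V\geq1$ and $d_U=d_V$ for all $U\subset V$ of codimension at most $g+1$. If no subspace is stable, we can start from $\Q^m$ and repeatedly lower $d_V$, losing at most $g+1$ dimensions each time. After at most $t-2$ steps we reach a $V$ with $d_V\leq1$ and $\dim V\geq g+2$. This contradicts (a).

So there is a stable $V$. Take one of least dimension, and put $r=d_V$. Since $d_U\leq\dim U$ for all $U$, stability gives $\dim V\geq r+g+1$. Equality would contradict (b). Hence $\dim V\geq r+g+2$.

Let $\Phi\subset V\setminus\{0\}$ be the finite set that (c) provides for $X_V$, and choose a hyperplane $V'\subset V$ disjoint from $\Phi$. Then $d_{V'}=r$, and $V'$ is not stable. So some $U\subset V'$ of codimension at most $g+1$ in $V'$ has $d_U<r$. Note that $\dim U\geq r$.

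Let $K\subset\C$ be the algebraic closure of $\Q(\Theta_U)$. The Zariski closure of $\Theta_V$ over $K$ has dimension $r-d_U>0$, and lies in $X_V$ and in a coset of codimension $\dim U$. By (c), some $l\in\Phi$ is constant on it, so $\Theta^l\in K$. Thus $d_{U+\Q l}=d_U<r$. But $l\notin V'$, so $U+\Q l$ has codimension at most $g+1$ in $V$. This contradicts the stability of $V$.
\end{proof}

\section{Proof of the main Theorems}

\begin{lem}\label{rows}
Assume Conjecture \ref{cit}. In the product case, suppose that for infinitely many $D$ there is a nonzero $l\in\Z^m$ with $z_D^{\,l\otimes e_j}=1$ for $j=1,\dots,n$. Then $d\geq n$.
\end{lem}

\begin{proof}
The coordinates of $\Theta$ are positive reals, so the smallest algebraic subgroup $G$ containing $\Theta$ is a torus. It contains $X$. The numbers $\Theta^{l\otimes e_j}=\exp((l\cdot\theta)\kappa_j)$ are multiplicatively independent, so the $n$ characters $x^{l\otimes e_j}$ are independent on $G$. By Lemma \ref{dense}.1, $X(\dim G-n)$ is dense in $X$. Conjecture \ref{cit}, applied in $G$, gives $n\leq d$.
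\end{proof}

\begin{proof}[Proof of Theorem I]
1. If $d=T(\exp\theta)<t$, then $X(m-t)$ is dense in $X$ by Lemma \ref{dense}.2. This contradicts Conjecture \ref{cit}.

2. By symmetry, assume $\gen(\theta,t)<m$ and $n\geq t$. Suppose that $d=T(\theta,\kappa)<t$. For infinitely many $D$ there is a nonzero $l\in\Z^m$ with $|l|\leq D$ and $|\exp(l\cdot\theta)-1|<\exp(-2C(mD)^t)$. As $l\cdot\theta$ is real, this gives
\[ |\exp((l\cdot\theta)\kappa_j)-1|\leq\exp(-S_{mD})\qquad(j=1,\dots,n) \]
for large $D$. By (\ref{van}), $z_{mD}^{\,l\otimes e_j}=1$ for all $j$. Lemma \ref{rows} yields $d\geq n\geq t$, a contradiction.

3. Suppose that $d+1<\frac{mn}{m+n}$, so that $d<\min(m,n)$. Apply Proposition \ref{dep} with $\mu=m$ and $\nu=n$. After exchanging $\theta$ and $\kappa$ if necessary, the rows of $Z_D$ are dependent over $\Q$ for infinitely many $D$. Lemma \ref{rows} yields $d\geq n$, a contradiction.
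\end{proof}

\begin{proof}[Proof of Theorem II]
1. Put $g=\gen(\theta,t)$, which is less than $m$. If $T(\exp\theta)<t$, then $X(g)$ is dense in $X$ by Lemma \ref{dense}.2. For $t=1$ we have $X=\{\exp\theta\}$, and this contradicts regularity. For $t\geq2$ the hypothesis says that $m>(t-1)(g+1)$, and we contradict Proposition \ref{rank}.

2. Suppose that $d=T(\theta,\kappa)<\frac{\mu\nu}{\mu+\nu}-1$. We have $Z_D\to Z_0$, and $\exp Z_D\in X$ for large $D$. By Proposition \ref{dep}, the first $\mu$ rows of $Z_D$ are dependent over $\Q$ for infinitely many $D$, or the first $\nu$ columns are. Proposition \ref{count} gives $d\geq n-\mu+2$ in the first case. Applied to the transposed matrices, it gives $d\geq m-\nu+2$ in the second.
\end{proof}

\appendix

\section{Proof of Proposition \ref{dep}}

The first lemma is a simple form of Masser's zero estimate \cite{Mas}, and the second is a simple form of Waldschmidt's auxiliary function \cite{Wal}. Working with $k$ copies of the variable is Philippon's device of redundant variables (\cite{Ph}, \cite[ch.~14]{LN}).

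\begin{lem}\label{zero}
Let $\sigma:\Z^\nu\to\Gm^\mu(\C)$ be a homomorphism, and let $L,R$ be positive integers with $(R+1)^\nu>(\mu L)^\mu$. Suppose that a nonzero $P\in\C[y_1,\dots,y_\mu]$, of degree at most $L$ in each variable, vanishes at $\sigma(r)$ for all $r\in\{0,\dots,\mu R\}^\nu$. Then $\sigma(r)^l=1$ for some nonzero $l\in\Z^\mu$ and $r\in\Z^\nu$ with $|l|\leq L$ and $|r|\leq R$.
\end{lem}

\begin{proof}
Let $Y_j$ be the set of $y\in\Gm^\mu$ such that $P(\sigma(r)y)=0$ for all $r\in\{0,\dots,jR\}^\nu$. Then $Y_0\supset\dots\supset Y_\mu\ni1$ and $\dim Y_0<\mu$. So $\dim Y_j=\dim Y_{j+1}$ for some $j<\mu$. Let $V$ be a component of $Y_{j+1}$ of this dimension. For each $r\in\{0,\dots,R\}^\nu$, the translate $\sigma(r)V$ is a component of $Y_j$.

Since $Y_j$ is defined by equations of degree at most $\mu L$, B\'ezout's inequality bounds the number of its components by $(\mu L)^\mu$. So two of the translates coincide, and $\sigma(r)V=V$ for some $r$ with $0<|r|\leq R$. Write $P=\sum q_ly^l$ and take $v\in V$. As $V\subset Y_0$, we have
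\[ \sum_lq_lv^l\,(\sigma(r)^l)^a=0\qquad\text{for all }a\in\Z. \]
By Vandermonde's determinant, two of the numbers $\sigma(r)^l$, $l\in\{0,\dots,L\}^\mu$, are equal. The difference of their exponents is the required $l$.
\end{proof}

\begin{lem}\label{aux}
Let $S$ be large in terms of $k$. Let $F_1,\dots,F_M$ be entire functions on $\C^k$, with $M\geq S^{k+2}$ and $\sum_i|F_i(\zeta)|\leq e^S$ for $|\zeta|\leq e$. Then there is a nonzero $p\in\{0,\pm1\}^M$ with $|\sum_ip_iF_i(\zeta)|\leq e^{-S}$ for $|\zeta|\leq1$.
\end{lem}

\begin{proof}
If $|p|\leq1$, Cauchy's inequality bounds each Taylor coefficient of $\sum p_iF_i$ of total order $h$ by $e^{S-h}$. At most $(3S+1)^k$ coefficients have order at most $3S$. The disc of radius $e^S$ can be covered by at most $e^{7S}$ sets of diameter $e^{-2S}$, and $2^M>\exp(7S(3S+1)^k)$. So there are two vectors in $\{0,1\}^M$ whose difference $p$ makes all these coefficients at most $e^{-2S}$ in modulus. Summing the Taylor series gives $|\sum p_iF_i(\zeta)|=O(S^ke^{-2S})$ for $|\zeta|\leq1$.
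\end{proof}

\begin{proof}[Proof of Proposition \ref{dep}]
Write $S,z,Z$ for $S_D,z_D,Z_D$. Implied constants do not depend on $D$. By hypothesis we can fix an integer $k\geq1$ with
\[ \beta:=\Bigl(1+\frac2k\Bigr)\Bigl(\frac1\mu+\frac1\nu\Bigr)<\frac1{d+1}. \]
Put
\[ L=\lceil S^{(1+2/k)/\mu}\rceil,\quad R=\lceil(\mu L)^{\mu/\nu}\rceil,\quad \Lambda=\{0,\dots,L\}^\mu,\quad B=\{0,\dots,\mu R\}^\nu. \]
Since $D\leq S\leq CD^{d+1}$, we have $LR=O(S^\beta)=o(D)=o(S)$.

Let $\rho=\max_{r\in B}|r\cdot\kappa|$, so that $0<\rho=O(R)$. For $\mathbf l=(l_1,\dots,l_k)\in\Lambda^k$ put
\[ F_{\mathbf l}(\zeta)=\exp\Bigl(\rho\sum_{a=1}^k(l_a\cdot\theta)\zeta_a\Bigr). \]
There are at least $S^{k+2}$ of these functions, and the sum of their moduli is at most $e^{O(LR)}\leq e^S$ for $|\zeta|\leq e$. Let $p=(p_{\mathbf l})$ be given by Lemma \ref{aux}. For $\mathbf r=(r_1,\dots,r_k)\in B^k$, the polynomial
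\[ f_{\mathbf r}(x)=\sum_{\mathbf l\in\Lambda^k}p_{\mathbf l}\prod_{a=1}^kx^{l_a\otimes r_a} \]
has size $O(LR)$, hence at most $D$. Its value at $\Theta$ is the value of $\sum p_{\mathbf l}F_{\mathbf l}$ at $\zeta=(r_a\cdot\kappa/\rho)_{a\leq k}$, and so has modulus at most $e^{-S}$. By (\ref{van}), $f_{\mathbf r}(z)=0$ for all $\mathbf r\in B^k$.

In other words, $p$ lies in the kernel of the $k$-th tensor power of the matrix $(z^{l\otimes r})_{r\in B,\,l\in\Lambda}$. Tensor powers of injective maps are injective, so this matrix itself has a nonzero kernel vector $(q_l)$. Apply Lemma \ref{zero} to $P=\sum q_ly^l$ and $\sigma(r)=(\prod_jz_{ij}^{r_j})_{i\leq\mu}$. We obtain nonzero $l\in\Z^\mu$ and $r\in\Z^\nu$ with $|l|\leq L$, $|r|\leq R$ and $z^{l\otimes r}=1$.

The number $l^\top Zr$ lies in $2\pi i\Z$, and differs from the real number $(l\cdot\theta)(r\cdot\kappa)$ by $O(LRe^{-3S})$. It is therefore zero, and
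\[ |l\cdot\theta|\,|r\cdot\kappa|=O(LRe^{-3S}). \]
So one of the two factors is $o(e^{-S})$.

Suppose that it is $|l\cdot\theta|$. For $j=1,\dots,n$, the binomial $x^{l\otimes e_j}-1$ then has size at most $D$ and modulus at most $e^{-S}$ at $\Theta$. By (\ref{van}), it vanishes at the same point $z$. Thus $l^\top Ze_j$ lies in $2\pi i\Z$, and comparison with the real number $(l\cdot\theta)\kappa_j$ shows that it is zero. Hence $l^\top Z=0$. If the small factor is $|r\cdot\kappa|$, the same argument gives $Zr=0$.
\end{proof}

\end{document}
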